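\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{maincor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cI}{\mathcal I}
\newcommand{\oT}{\overline T{}}
\newcommand{\uT}{\underline T{}}

\begin{document}

\title[Generic dynamics of contact Hamilton--Jacobi equations]{Generic convergence and finitely many attractors for non-monotone contact Hamilton--Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the generic large-time behavior of $\partial_tu+H(x,u,Du)=V(x)$ on a closed manifold, with no monotonicity assumption in $u$. For continuous coercive $H$, not necessarily convex, and all but countably many constants $V$, the initial data with bounded non-convergent solutions form a meagre set. For dissipative $H$, strictly convex in $Du$ and $C^1$ in $u$, and an open and dense set of potentials $V$, finitely many exponentially stable stationary solutions attract an open and dense set of initial data. The limit is given by an explicit rule. Some exceptional equations must be excluded: we exhibit a real-analytic Tonelli Hamiltonian for which an open set of initial data gives bounded solutions that do not converge.
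\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold and $V,\varphi\in C(M)$. We study viscosity solutions of
\begin{equation}\label{eq}
\partial_tu+H(x,u,Du)=V(x)\quad\text{in }M\times(0,\infty),\qquad u(\cdot,0)=\varphi .
\end{equation}
The standing assumption is:
\begin{itemize}
\item[(H1)] $H$ is continuous, $H(x,0,p)\to+\infty$ as $|p|\to\infty$ uniformly in $x$, and there is $\lambda>0$ with $|H(x,u,p)-H(x,u',p)|\le\lambda|u-u'|$.
\end{itemize}
We write $T_t^V\varphi$, or $T_t\varphi$, for $u(\cdot,t)$. The norm $\|\cdot\|$ is the supremum norm, and convergence of functions means uniform convergence. The notation $\varphi<\psi$ means strict inequality at every point. The half-relaxed limits are
\[
\oT^V\varphi(x)=\limsup_{y\to x,\ t\to\infty}T_t^V\varphi(y),\qquad
\uT^V\varphi(x)=\liminf_{y\to x,\ t\to\infty}T_t^V\varphi(y).
\]
A \emph{sink} is an exponentially stable stationary solution $w$: for some $C,\kappa>0$ and all $\varphi$ near $w$, $\|T_t\varphi-w\|\le Ce^{-\kappa t}\|\varphi-w\|$. A \emph{forward solution} is a function $b$ such that $-b$ is a viscosity solution of $H(x,-u,-Du)=V$. We call $H$ \emph{Tonelli} if it is $C^2$, superlinear in $p$, and $\partial_p^2H>0$.

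\subsection*{Previous results}
If $H$ is Tonelli and independent of $u$, every bounded solution converges. This is Fathi's theorem \cite{F}; see \cite{BS,DS} for weaker hypotheses. Su, Wang and Yan \cite{SWY} extended it to Hamiltonians that are nondecreasing in $u$. In these cases $T_t$ is nonexpansive. Without monotonicity, the main known results are the following.

\begin{itemize}
\item For convex $H$ satisfying (H1), Ni, Wang and Yan \cite{NWY} proved a representation formula for $T_t$, and convergence when $\varphi$ is a forward solution. Ishii, Wang, Wang and Yan \cite{IWWY} showed that $\uT\varphi$ is a stationary solution whenever the orbit is bounded.
\item Bounded solutions need not converge. Wang, Yan and Zhao \cite{WYZ1,WYZ2} found periodic and almost periodic ones.
\item Ruan, Wang and Yan \cite{RWY}, and Ni and Yan \cite{NY}, proved that a stationary solution is exponentially stable if $\partial_uH$ has positive mean for its Mather measures. They obtain uniqueness and global convergence when this sign condition holds globally.
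\item For the affine model $H=a(x)u+h(x,p)$ with constant $V$, there is a global theory due to Jin, Yan and Zhao \cite{JYZ1,JYZ2} and Ni and Wang \cite{NW}. In particular \cite{JYZ2}, if $h$ is Tonelli, $a$ changes sign and $V$ exceeds a critical value, there is exactly one sink. Its basin is $\{\varphi>b\}$ for a forward solution $b$.
\end{itemize}

To our knowledge, there was no description of the global dynamics for general nonlinear dependence on $u$. Hirsch's generic convergence theorem \cite{Hi} does not apply, since first-order equations are not strongly monotone. Theorem~\ref{C} below shows that its conclusion can in fact fail.

\subsection*{New results}
The first theorem needs no convexity.

\begin{mainthm}[Generic convergence]\label{A}
Assume \emph{(H1)}, and let $V\equiv c$ be constant.
\begin{enumerate}
\item[(a)] For each $\varphi\in C(M)$ and all but countably many $c$, the orbit $T^c_t\varphi$ is unbounded or converges to a stationary solution.
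\item[(b)] There is a countable set $E\subset\R$, depending only on $H$, such that the following hold for $c\notin E$. If $\varphi<\psi$ have bounded orbits, then $\oT^c\varphi\le w\le\uT^c\psi$ for some stationary solution $w$. The set $\mathcal N_c$ of data with bounded non-convergent orbits is meagre in $C(M)$, and it meets each line $\varphi+\R$ in a countable set.
\end{enumerate}
\end{mainthm}

The main theorem uses two more assumptions.
\begin{itemize}
\item[(H2)] $H$ is convex in $p$, and $\partial_uH$ exists and is continuous. Either $H$ is strictly convex in $p$, or $\partial_uH$ is independent of $p$.
\item[(D)] $H(x,u,0)\to\pm\infty$ as $u\to\pm\infty$, uniformly in $x$.
\end{itemize}
The dissipativity condition (D) keeps solutions bounded. It places no restriction on $H$ in any bounded range of $u$.

\begin{mainthm}[Finitely many attractors]\label{B}
Assume \emph{(H1)}, \emph{(H2)} and \emph{(D)}. There is an open and dense set $\mathcal G\subset C(M)$ with the following property. For each $V\in\mathcal G$ there are finitely many sinks $w_0,\dots,w_N$ and forward solutions $b_1,\dots,b_N$ such that, with $b_0=-\infty$, every $\varphi\in C(M)$ satisfies
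\begin{equation}\label{bounds}
\max\{w_i:b_i<\varphi\}\le\uT^V\varphi\le\oT^V\varphi\le\max\{w_i:b_i\le\varphi\}.
\end{equation}
If $\min_M(\varphi-b_i)\ne0$ for $i=1,\dots,N$, then $\max\{w_i:b_i<\varphi\}$ is one of the sinks, and $T_t^V\varphi$ converges to it exponentially fast.

If $H$ is Tonelli, then $\mathcal G\cap C^\infty(M)$ is also dense in $C^1(M)$.
\end{mainthm}

Thus the basins of the sinks cover an open and dense set, which misses at most $N$ points of each line $\varphi+\R$. In particular, the $w_i$ are the only Lyapunov stable stationary solutions. Without (D) we obtain the following.

\begin{maincor}
Assume \emph{(H1)} and \emph{(H2)}. For a residual set of $V\in C(M)$, and for a residual set of $V\in C^1(M)$ if $H$ is Tonelli, the following hold. Each bounded subset of $C(M)$ contains finitely many sinks. For an open and dense set of data $\varphi$, the orbit $T_t^V\varphi$ converges exponentially to a sink, or tends uniformly to $+\infty$ or to $-\infty$.
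\end{maincor}

Exceptional data cannot be avoided in Theorem~\ref{A}. For $H=\frac12p^2+p-u$ on $\R/\mathbb Z$ and every $c$, the function $\frac12\operatorname{dist}(x-t,\mathbb Z)^2-c$ is a periodic solution, of the kind studied in \cite{WYZ1}. Exceptional equations cannot be avoided either, even among Tonelli Hamiltonians.

\begin{mainthm}[An open set of non-convergent solutions]\label{C}
On $M=(\R/2\pi\mathbb Z)^3$ let $V=0$ and
\[
H=\tfrac12|p|^2+p_1\sin x_1-p_2\cos x_1\sin x_2+p_3+4u\cos x_1\cos x_2 .
\]
There is a nonempty open set of data in $C(M)$ whose orbits are bounded and do not converge.
\end{mainthm}

We do not know whether, for smooth $H$, the set $\mathcal G$ can be taken dense in $C^r(M)$ for $r\ge2$.

\subsection*{Method}
Strict subsolutions divide part of $M\times\R$ into \emph{recurrence classes}, each lying between two Lipschitz graphs. A thin class of thickness $d(x)$ is destroyed by raising $V$ by $o(d(x))$. Raising $V$ may split other classes into new thin ones, so this step must be repeated infinitely often. However, the classes destroyed above a point $x$ occupy disjoint intervals, and so the total change in $V(x)$ stays small. This yields an open set of potentials with finitely many classes. A second monotone iteration makes the associated stationary solutions exponentially stable.

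Several ideas come from earlier work. Observation \eqref{hirsch} and the form of Theorem~\ref{A}(b) follow Hirsch \cite{Hi}. Discarding countably many parameters in a monotone family is familiar in control theory \cite{CK}. The recurrence classes are modelled on the description of the Aubry set by strict subsolutions \cite{FS} and on Conley theory for cone fields \cite{BeS}. Genericity with respect to potentials is Ma\~n\'e's notion \cite{Ma}, and Theorem~\ref{B} is an analogue of the finitude of attractors in Palis's program \cite{P}.

\section{Generic convergence}

We use the following standard facts, valid under (H1); see \cite{B}. Problem \eqref{eq} has a unique continuous solution, which is locally Lipschitz if $\varphi$ is Lipschitz. Continuous sub- and supersolutions satisfy the comparison principle. Bounded stationary subsolutions are Lipschitz, with a constant controlled by their norm and by $\|V\|$. If an orbit is bounded, then $\oT\varphi$ is a stationary subsolution. If in addition $\oT\varphi=\uT\varphi$, the orbit converges to a stationary solution. Under (D), large constants are barriers, so orbits are bounded, locally uniformly in $(V,\varphi)$.

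By comparison, for $c>0$,
\begin{equation}\label{gain}
T_t^{V+c}\psi\ge T_t^V\psi+c\,(1-e^{-\lambda t})/\lambda .
\end{equation}
We also need the following observation:
\begin{equation}\label{hirsch}
T_\tau\psi>\psi\ \text{ for some }\tau>0\quad\Longrightarrow\quad T_t\psi\ge\psi\ \text{ for all large }t.
\end{equation}
Indeed, the hypothesis persists for $\tau$ in an open interval, and every large $t$ is a sum of elements of that interval. The same holds with the inequalities reversed.

\begin{lemma}\label{gap}
Assume \emph{(H1)} and \emph{(D)}. Then $\oT^V\varphi\le\uT^{V+c}\varphi$ for every $c>0$.
\end{lemma}

\begin{proof}
Write $u(t)=T_t^V\varphi$ and choose $R>0$ with $|u|\le R$. Since $H$ is bounded below for $|u|\le R$, there is $C\ge0$ with $\partial_tu\le C$ in the viscosity sense. Hence $u(t+s)\le u(t)+Cs$ for $s\ge0$. For $t>\eps>0$ put
\[
z_t(x)=\max_{s\ge0}\big\{u(x,s)-2R(s-t)^2/\eps^2\big\}.
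\]
Maximizers satisfy $|s-t|\le\eps$, so
\begin{equation}\label{sandwich}
u(t)\le z_t\le u(t-\eps)+2C\eps .
\end{equation}
Suppose that $\phi$ is $C^1$ and $z_t-\phi$ has a local maximum at $x$. Let $s$ be a maximizer for $z_t(x)$. The subsolution inequality for $u$ at $(x,s)$ gives
\[
H(x,u(x,s),D\phi(x))\le V(x)+4R/\eps .
\]
By coercivity, the functions $z_t$ are therefore equi-Lipschitz for fixed $\eps$. Using \eqref{sandwich} and letting $\eps\to0$, we get
\begin{equation}\label{pointwise}
\oT^V\varphi(x)=\limsup_{t\to\infty}u(x,t).
\end{equation}

Now fix $\eps$ with $(2C+1)\eps<c(1-e^{-\lambda})/\lambda$. Call $s$ \emph{good} if $T_\tau^{V+c}u(s)>u(s)$ for some $\tau>0$. We claim that all large $s$ are good. Otherwise, the Arzel\`a--Ascoli theorem gives two times $s,s'$, neither good, with $s'\ge s+1+\eps$ and $z_s\le z_{s'}+\eps$. By \eqref{sandwich} and \eqref{gain},
\[
u(s)\le u(s'-\eps)+(2C+1)\eps<T^{V+c}_{s'-\eps-s}u(s),
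\]
a contradiction.

If $s$ is good, \eqref{hirsch} gives $T_t^{V+c}\varphi\ge T_{t-s}^{V+c}u(s)\ge u(s)$ for all large $t$. Thus $\uT^{V+c}\varphi\ge u(s)$ for all large $s$, and \eqref{pointwise} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
For $n\in\mathbb N$, choose a smooth function $k_n(u)$ that vanishes on $[-n,n]$ and has derivative $\lambda+1$ for large $|u|$. Then
\begin{equation}\label{trunc}
H_n=H+k_n(u)
\end{equation}
satisfies (H1) and (D). Solutions with values in $[-n,n]$ are the same for $H$ and $H_n$. Taking countable unions of the exceptional sets, we may therefore assume (D).

(a) The functions $\oT^c\varphi$ are nondecreasing in $c$, and equi-Lipschitz for bounded $c$. The monotone function $c\mapsto\int_M\oT^c\varphi$ is continuous outside a countable set. At a point of continuity, Lemma~\ref{gap} gives
\[
\oT^c\varphi=\sup_{c'<c}\oT^{c'}\varphi\le\uT^c\varphi,
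\]
so the orbit converges.

(b) Let $(\varphi_j)$ be dense in $C(M)$, and let $E$ be the union of their exceptional sets in (a). Fix $c\notin E$. If $\varphi<\psi$, choose $j$ with $\varphi<\varphi_j<\psi$ and take $w=\lim_tT_t^c\varphi_j$. This proves the first assertion.

Put $f(\varphi)=\int_M\oT^c\varphi$ and $f_\pm(\varphi)=\lim_{a\downarrow0}f(\varphi\pm a)$. If $f_+(\varphi)=f_-(\varphi)$, then as above
\[
\oT^c\varphi=\sup_{a>0}\oT^c(\varphi-a)\le\uT^c\varphi .
\]
Hence $\mathcal N_c\subset\bigcup_k\{f_+-f_-\ge1/k\}$. Because $f$ is monotone, $f_+$ is upper semicontinuous and $f_-$ is lower semicontinuous on $C(M)$. So each set in this union is closed. By monotonicity it meets each line $\varphi+\R$ in a countable set, and hence it has empty interior.
\end{proof}

\section{Tools for convex Hamiltonians}

From now on $H$ satisfies (H1) and (H2). Convexity and coercivity give constants $\nu,C>0$ with
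\begin{equation}\label{linear}
H(x,0,p)\ge\nu|p|-C .
\end{equation}
Write $H[v]=H(x,v,Dv)$. A function $v\in C(M)$ is a stationary subsolution if and only if it is Lipschitz and $H[v]\le V$ almost everywhere. It is \emph{strict} if $H[v]\le V-\eps$ a.e.\ for some $\eps>0$. Let $\cS(V)$ and $\cS^\circ(V)$ be the sets of subsolutions and of strict subsolutions.

Both sets are stable under $\max$ and $\min$, and $\cS(V)$ is closed in $C(M)$. If $v$ is strict, so is $v+a$ for small $|a|$. For each $\eps>0$, every $v\in\cS(V)$ is a limit of smooth elements of $\cS(V+\eps)$ with almost the same Lipschitz constant; see \cite{FM}.

\subsection{Calibrated curves}
Let $L(x,u,\xi)=\sup_p\{p\cdot\xi-H(x,u,p)\}$. We use the following results of \cite[Theorem~1 and Proposition~D.4]{NWY}. Every solution of \eqref{eq} satisfies
\begin{equation}\label{dom}
u(\gamma(t),t)-u(\gamma(s),s)\le\int_s^t\big[L\big(\gamma(r),u(\gamma(r),r),\dot\gamma(r)\big)+V(\gamma(r))\big]\,dr\qquad(s<t)
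\end{equation}
along every absolutely continuous curve. For a stationary solution, each point is the endpoint $\gamma(0)$ of a \emph{calibrated} curve $\gamma:(-\infty,0]\to M$, that is, one giving equality in \eqref{dom}. Applying this to $H(x,-u,-p)$ shows that a forward solution has a calibrated curve $\gamma:[0,\infty)\to M$ starting at each point. By smoothing, \eqref{dom} also holds for every element of $\cS(V)$.

\begin{lemma}\label{curves}
\begin{enumerate}
\item[(i)] Let $w$ be a stationary solution, and let $v'\in\cS^\circ(V)$ exceed $w$ somewhere. Then there is $x$ such that $w(x)<v'(x)$ and $w(x)\ne v(x)$ for all $v\in\cS^\circ(V)$.
\item[(ii)] If $b$ is a forward solution and $T_t\varphi>b$ for some $t$, then $\varphi>b$.
\item[(iii)] Every orbit is bounded, or tends uniformly to $+\infty$, or tends uniformly to $-\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a calibrated curve $\gamma$ for $w$ ending at a point where $w<v'$. Let $x$ be an accumulation point of $\gamma(s)$ as $s\to-\infty$. If $H[v]\le V-\eps$, then $F=(w-v)\circ\gamma$ satisfies $F'\ge\eps-\lambda|F|$ a.e. Thus $F'\ge\eps/2$ in the band $|F|\le\eps/(2\lambda)$. So $F$ crosses this band only upwards, at most once, and in finite time. It follows that $w(x)\ne v(x)$, and that $F(0)<0$ implies $w(x)<v(x)$.

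(ii) Suppose $\varphi(x)\le b(x)$. Let $\gamma$ be calibrated for $b$ with $\gamma(0)=x$, and put $F(t)=(T_t\varphi-b)(\gamma(t))$. Then $F(0)\le0$ and $F(t)-F(s)\le\lambda\int_s^t|F|$ for $s<t$. Gronwall's inequality, applied on an interval where $F>0$, shows that $F\le0$ for all times.

(iii) By \eqref{linear}, $L+V\le C'+\lambda|u|$ for $|\xi|\le\nu$. Let $t_1=\operatorname{diam}(M)/\nu$. Applying \eqref{dom} to geodesics starting at a minimum point gives
\[
\max T_{t+t_1}\varphi\le\Phi(\min T_t\varphi),
\]
where $\Phi$ is the time-$t_1$ map of $\dot z=C'+\lambda|z|$, an increasing homeomorphism of $\R$. If the orbit is unbounded above, it follows that $\sup_s\min T_s\varphi=+\infty$. By \eqref{hirsch} there is $t_0$ with $T_t\varphi\ge\varphi$ for $t\ge t_0$. Then $T_{t+s}\varphi\ge T_s\varphi$ for all $t\ge t_0$ and $s\ge0$, so the orbit tends uniformly to $+\infty$. If the orbit is unbounded below, the same estimate gives $\inf_s\max T_s\varphi=-\infty$, and we argue symmetrically.
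\end{proof}

\subsection{Bounds and approximate convexity}\label{setup}
Until the end of the proof of Theorem~\ref{B}, we assume (D) and fix $V_0\in C(M)$. All potentials will satisfy $\|V-V_0\|<1$. Choose $R\ge2$ such that, for all these $V$,
\[
H(x,a,0)>V(x)\ \text{ for }a\ge R-1,\qquad H(x,a,0)<V(x)\ \text{ for }a\le1-R .
\]
Constants $a\le1-R$ are strict subsolutions. Testing at a maximum point shows that every subsolution satisfies $v<R-1$. By \eqref{linear}, subsolutions satisfy $|Dv|\le C(1+|v|)$, so the functions $\log(1+|v|)$ are equi-Lipschitz. Hence there is $K\ge R$ such that
\begin{equation}\label{K}
v\in\cS(V),\quad\max v\ge-R\qquad\Longrightarrow\qquad|v|\le K,\quad|Dv|\le K .
\end{equation}

\begin{lemma}\label{perron}
Let $\mathcal A\subset\cS(V)$ be nonempty, relatively open and closed, and stable under $\max$ and $\min$. Then $\mathcal A$ has a greatest element, which is a stationary solution. If $\max v\ge-R$ for all $v\in\mathcal A$, it also has a least element, which is a forward solution.
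\end{lemma}

\begin{proof}
The elements of $\mathcal A$ above a given one form a compact set stable under $\max$. So there is a greatest element $w$. If $w$ were not a supersolution, Perron's bump construction \cite{I}, which uses only the continuity of $H$, would give larger subsolutions arbitrarily close to $w$. These would lie in $\mathcal A$, a contradiction. Under the second hypothesis $\mathcal A$ is compact by \eqref{K}, and the same argument applies to $-\mathcal A$ and $H(x,-u,-p)$.
\end{proof}

\begin{lemma}\label{convex}
There is a continuous nondecreasing function $\Omega\ge0$, with $\Omega(s)=o(s)$ as $s\to0$, such that
\begin{equation}\label{ac}
H(x,u_\theta,p_\theta)\le(1-\theta)H(x,u_0,p_0)+\theta H(x,u_1,p_1)+\theta(1-\theta)\,\Omega(|u_1-u_0|)
\end{equation}
whenever $|u_i|,|p_i|\le4K$ and $\theta\in[0,1]$. Here $(u_\theta,p_\theta)=(1-\theta)(u_0,p_0)+\theta(u_1,p_1)$. If $H$ is Tonelli, one can take $\Omega(s)=As^2$ for some $A>0$.
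\end{lemma}

\begin{proof}
Let $\sigma$ be a bounded concave modulus of continuity for $\partial_uH$ on the given compact set. Put $s=|u_1-u_0|$ and $r=|p_1-p_0|$. By the mean value theorem,
\begin{multline*}
(1-\theta)H(x,u_\theta,p_0)+\theta H(x,u_\theta,p_1)\\
\le(1-\theta)H(x,u_0,p_0)+\theta H(x,u_1,p_1)+\theta(1-\theta)\,s\,\sigma(s+r).
\end{multline*}
If $\partial_uH$ is independent of $p$, we can replace $\sigma(s+r)$ by $\sigma(s)$ and take $\Omega(s)=s\sigma(s)$.

If $H$ is strictly convex, the left side exceeds $H(x,u_\theta,p_\theta)$ by at least $\theta(1-\theta)\mu(r)$, where $\mu$ is nondecreasing, $\mu(0)=0$, and $\mu(r)>0$ for $r>0$. Indeed, for fixed $(x,u)$ the convexity gap is concave in $\theta$, and its value at $\theta=1/2$ is bounded below by compactness. Then
\[
\Omega(s)=\sup_{0\le r\le8K}\{s\sigma(s+r)-\mu(r)\}
\]
has the required properties. In the Tonelli case we may take $\sigma(r)\le Cr$ and $\mu(r)=r^2/C$, which gives the quadratic bound.
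\end{proof}

\begin{lemma}\label{sink}
Let $w$ be a stationary solution for $V$, and let $v\in\cS(W)$ for some $W\in C(M)$. Assume that both are $K$-Lipschitz and bounded by $K$. Suppose that, for some $\kappa>0$, the function $\phi=w-v$ satisfies
\[
\phi>0,\qquad W<V-\kappa\phi,\qquad\Omega(2\phi)<\kappa\phi/2 .
\]
Then $w$ is a sink.
\end{lemma}

\begin{proof}
The inequalities are strict, so we may assume that $v$ is smooth, with $|v|,|Dv|\le2K$. Let $\theta\in[0,1]$. By \eqref{ac},
\[
H[w-\theta\phi]\le V-\theta\kappa\phi/2 .
\]
Next let $z=w+\theta\phi$, and let $q$ be in the subdifferential of $z$ at $x$. Then $p=(q+\theta Dv(x))/(1+\theta)$ is in the subdifferential of $w$, and at $x$
\[
(w,p)=\tfrac1{1+\theta}(z,q)+\tfrac\theta{1+\theta}(v,Dv).
\]
Since $w$ is a supersolution, \eqref{ac} gives
\[
(1+\theta)V\le H(x,z,q)+\theta(V-\kappa\phi)+\theta\,\Omega(2\phi).
\]
So $H(x,z,q)\ge V+\theta\kappa\phi/2$.

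Consequently $w-\theta e^{-\kappa t/2}\phi$ is a subsolution of \eqref{eq}, and $w+\theta e^{-\kappa t/2}\phi$ is a supersolution. If $\|\varphi-w\|\le\min\phi$, apply the comparison principle with $\theta=\|\varphi-w\|/\min\phi$.
\end{proof}

\section{Potentials with finitely many recurrence classes}

\subsection{Classes}
Let $\cR(V)$ be the set of points of $M\times[-R,R]$ that lie on the graph of no strict subsolution. It is compact and contains $M\times[R-1,R]$. We say that $v$ is \emph{below} the point $(x,a)$ if $v(x)<a$, and \emph{above} it if $v(x)>a$.

Two points of $\cR(V)$ are equivalent if each $v\in\cS^\circ(V)$ is below both or above both. The equivalence classes are the \emph{$V$-classes}. Exactly one class, the \emph{top class}, has no strict subsolution above it. For a class $\Gamma$ put
\[
\ell_\Gamma=\sup\{v\in\cS^\circ(V):v\text{ is below }\Gamma\},\qquad
h_\Gamma=\inf\{v\in\cS^\circ(V):v\text{ is above }\Gamma\},
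\]
with the convention $h_\Gamma=R$ for the top class. The constant $-R$ is below every class. By \eqref{K} and stability under $\max$ and $\min$, the functions $\ell_\Gamma$ and $h_\Gamma$ are $K$-Lipschitz and bounded by $K$. They belong to $\cS(V)$, except for $h_\Gamma$ when $\Gamma$ is the top class.

Small translates of a strict subsolution are strict. Hence $v<\ell_\Gamma$ everywhere if $v\in\cS^\circ(V)$ is below $\Gamma$, and $v>h_\Gamma$ everywhere if it is above $\Gamma$. It follows that
\begin{equation}\label{lens}
\Gamma=\{(x,a):\ell_\Gamma(x)\le a\le h_\Gamma(x)\}.
\end{equation}
The \emph{thickness} $d_\Gamma=(h_\Gamma-\ell_\Gamma)_+$ is $2K$-Lipschitz. Since the classes are disjoint, $\sum_\Gamma d_\Gamma\le2R$.

For $r\in(0,1]$, a class with $\max d_\Gamma\ge r$ has volume bounded below by a positive constant depending on $r$. The number of such classes is therefore at most some $n(r)<\infty$, independent of $V$.

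If $V\le V'$, then $\cR(V')\subset\cR(V)$, and each $V'$-class lies in a $V$-class.

\begin{lemma}\label{kill}
Let $\Gamma$ be a $V$-class other than the top class. If $V'>V+\Omega(d_\Gamma)$, then $\Gamma\cap\cR(V')=\emptyset$.
\end{lemma}

\begin{proof}
Both $\ell_\Gamma$ and $\ell_\Gamma+d_\Gamma=\max(\ell_\Gamma,h_\Gamma)$ lie in $\cS(V)$. By \eqref{ac}, $\ell_\Gamma+\theta d_\Gamma\in\cS^\circ(V')$ for $0\le\theta\le1$. By \eqref{lens}, the graphs of these functions cover $\Gamma$.
\end{proof}

\subsection{Removing the thin classes}

\begin{proposition}\label{finite}
For each $\eps\in(0,1)$ there are $V_*\in C(M)$ and $\delta>0$, with $V_0<V_*-\delta$ and $V_*<V_0+\eps$, such that:
\begin{enumerate}
\item[(i)] there are finitely many $V_*$-classes $\Gamma_1,\dots,\Gamma_m$;
\item[(ii)] if $V_*-\delta<V<V_*$, every $V$-class contains one of the $\Gamma_i$;
\item[(iii)] if $H$ is Tonelli and $V_0$ is Lipschitz, then $V_*-V_0$ is $\eps$-Lipschitz.
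\end{enumerate}
\end{proposition}

\begin{proof}
For small $\rho\in(0,1]$, choose a convex nondecreasing $C^1$ function $\beta$ on $[0,\infty)$ with
\[
\beta(0)=0,\qquad\beta\ge2\Omega\ \text{ on }[0,\rho],\qquad\beta(2R)<\eps/2 .
\]
In general take $\beta(s)=2s\sup_{0<r\le\rho}\Omega(r)/r$. In the Tonelli case take $\beta'(s)=4A\min(s,\rho)$. In both cases $\beta(2R)\to0$ as $\rho\to0$. Note that $\beta$ is superadditive.

Call a class \emph{thick} if $\max d_\Gamma\ge\rho$, and \emph{thin} otherwise. The top class is thick. Define a function on $M$ by
\[
B(V)=\sum_{\Gamma\text{ thick $V$-class}}\beta(d_\Gamma).
\]
Then $0\le B(V)\le\beta(2R)$. There are at most $n(\rho)$ terms, so the functions $B(V)$ are equi-Lipschitz.

Let $V\le V'$. Each thick $V'$-class lies in a thick $V$-class, so superadditivity gives $B(V)\ge B(V')$. More precisely, suppose that a vertical interval $\{x\}\times J$ lies in a thick $V$-class and meets no thick $V'$-class. Then
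\begin{equation}\label{budget}
B(V)(x)-B(V')(x)\ge\beta(|J|).
\end{equation}

\emph{Step 1: the iteration.} Put $\eta=\eps/2$ and, for $k\ge0$,
\[
V_{k+1}=V_0+\eta(1-2^{-k-1})+\beta(2R)-B(V_k).
\]
With the convention $B(V_{-1})=\beta(2R)$, we have
\begin{equation}\label{incr}
V_{k+1}-V_k=\eta2^{-k-1}+B(V_{k-1})-B(V_k).
\end{equation}
By induction the sequence is strictly increasing. It is bounded and equicontinuous, so it converges to some $V_*<V_0+\eps$.

We claim that
\begin{equation}\label{claim}
\cR(V_{k+1})\text{ is contained in the union of the thick $V_k$-classes.}
\end{equation}
Let $\Gamma$ be a thin $V_k$-class. Then $B(V_{k-1})-B(V_k)\ge\beta(d_\Gamma)$. For $k=0$ this is superadditivity. For $k\ge1$ it follows from \eqref{budget}, because by induction $\Gamma$ lies in a thick $V_{k-1}$-class. Thus $V_{k+1}>V_k+\Omega(d_\Gamma)$, and Lemma~\ref{kill} proves \eqref{claim}.

\emph{Step 2: the limit.} Since $V_k\uparrow V_*$ uniformly, we have $\cS^\circ(V_*)=\bigcup_k\cS^\circ(V_k)$ and $\cR(V_*)=\bigcap_k\cR(V_k)$.

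Let $\Gamma$ be a $V_*$-class, and let $\Gamma^k$ be the $V_k$-class containing it. For large $k$, $\Gamma^k$ is the top class if and only if $\Gamma$ is. By the definitions, $\ell_{\Gamma^k}\uparrow\ell_\Gamma$ and $h_{\Gamma^k}\downarrow h_\Gamma$, and the convergence is uniform. By \eqref{claim} every $\Gamma^k$ is thick, so $\Gamma$ is thick. This proves (i).

For large $k$ the classes $\Gamma_1^k,\dots,\Gamma_m^k$ are distinct, because finitely many strict subsolutions separate the $\Gamma_i$. For large $k$ they are also the only thick $V_k$-classes. Indeed, any other one lies in $\cR(V_k)\setminus\cR(V_*)$, whose volume tends to zero. Therefore $B(V_k)\to B(V_*)$, and
\begin{equation}\label{limit}
V_*=V_0+\eta+\beta(2R)-B(V_*),\qquad V_*-V_k>B(V_k)-B(V_*).
\end{equation}

\emph{Step 3: proof of} (ii). Fix $k$ large enough for the statements of Step~2, and such that
\[
\|\ell_{\Gamma_i^k}-\ell_{\Gamma_i}\|\le\rho,\qquad\|h_{\Gamma_i^k}-h_{\Gamma_i}\|\le\rho\qquad(1\le i\le m).
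\]
Choose $\delta>0$ with $V_*-\delta\ge\max\{V_{k+1},(V_k+V_*)/2\}$, and let $V_*-\delta<V<V_*$.

Suppose that a $V$-class $\Delta$ contains no $\Gamma_i$. By \eqref{claim}, $\Delta\subset\Gamma_i^k$ for some $i$. Since $\Gamma_i$ lies in a different $V$-class, some $v\in\cS^\circ(V)$ separates $\Delta$ from $\Gamma_i$. Write $\ell=\ell_{\Gamma_i^k}$ and $h=h_{\Gamma_i^k}$, and set
\[
(v_0,v_1)=
\begin{cases}
\big(\ell,\ \max(\ell,\min(v,h))\big)&\text{if $v$ is above $\Delta$ and below $\Gamma_i$},\\
\big(h,\ \min(h,\max(v,\ell))\big)&\text{if $v$ is below $\Delta$ and above $\Gamma_i$}.
\end{cases}
\]
If $\Gamma_i$ is the top class, only the first case occurs, and then $\min(v,h)=v$. So in all cases $v_0\in\cS(V_k)$ and $v_1\in\cS^\circ(V)$. Both functions are $K$-Lipschitz and bounded by $K$, and $\Delta$ lies in the closed region between their graphs.

Let $d=|v_1-v_0|$. We have $v<\ell_{\Gamma_i}$ in the first case and $v>h_{\Gamma_i}$ in the second, so $d\le\rho$. The open vertical interval between $v_0(x)$ and $v_1(x)$ lies in $\Gamma_i^k\setminus\Gamma_i$, and hence misses $\cR(V_*)$. By \eqref{budget} and \eqref{limit},
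\[
V-V_k>\tfrac12(V_*-V_k)>\tfrac12\beta(d)\ge\Omega(d).
\]
For $v_\theta=(1-\theta)v_0+\theta v_1$, inequality \eqref{ac} gives
\[
H[v_\theta]\le(1-\theta)\big(V_k+\Omega(d)\big)+\theta H[v_1].
\]
Hence $v_\theta\in\cS^\circ(V)$ for all $\theta\in[0,1]$. The graphs of these functions cover $\Delta$, which contradicts $\Delta\subset\cR(V)$.

\emph{Step 4: proof of} (iii). In this step the constants $C$ do not depend on $\rho$. Write $d_i=d_{\Gamma_i}$. By \eqref{limit},
\begin{equation}\label{grad}
|D(V_*-V_0)|\le4A\sum_i\min(d_i,\rho)\,|Dd_i|\le16AKR\quad\text{a.e.}
\end{equation}
So the Lipschitz constant of $V_*$ is bounded independently of $\rho$. We improve \eqref{grad} by showing that $|Dd_i|$ is small when $\max d_i$ is small.

Each $\ell_{\Gamma_i}$ is a stationary solution for $V_*$. Indeed, for small $c>0$, Lemma~\ref{perron} applies to the set of $v\in\cS(V_*-c)$ below $\Gamma_i$. Its greatest element is a solution for $V_*-c$, and it converges to $\ell_{\Gamma_i}$ as $c\downarrow0$. Likewise, $h_{\Gamma_i}$ is a forward solution unless $\Gamma_i$ is the top class.

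Let $w=\ell_{\Gamma_i}$, and let $\gamma$ be a calibrated curve for $w$ ending at $x$. Put $\widetilde L(x,\xi)=L(x,w(x),\xi)+V_*(x)$. Since $\widetilde L(\gamma,\dot\gamma)=(w\circ\gamma)'\le K|\dot\gamma|$, superlinearity gives $|\dot\gamma|\le C$. Work in a fixed finite atlas. For bounded $\xi$, the function $\widetilde L$ is Lipschitz in $x$ and $C^2$ in $\xi$, with uniform bounds. For small $y$, put $\tau=|y|^{1/2}$ and apply \eqref{dom} to the two curves $\gamma(s)\pm(1+s/\tau)y$, $-\tau\le s\le0$. Adding the results gives
\[
w(x+y)+w(x-y)-2w(x)\le C\big(\tau|y|+|y|^2/\tau\big)=2C|y|^{3/2}.
\]
The same argument applies to $-h_{\Gamma_i}$. So $g=h_{\Gamma_i}-\ell_{\Gamma_i}$ satisfies
\[
g(x+y)-g(x)\ge2\big(g(x+y/2)-g(x)\big)-C|y|^{3/2}.
\]
We iterate this at a point where $g$ is differentiable. Since $\sum_j2^{-j/2}<\infty$, we obtain
\[
g(x+y)-g(x)\ge Dg(x)\cdot y-C|y|^{3/2}.
\]

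Suppose that $\max d_i<r$ with $r$ small, and that $g(x)>0$. Then the left side is at most $r$. Taking $y$ in the direction of $Dg(x)$, with $|y|=r^{2/3}$, gives $|Dd_i|\le Cr^{1/3}$ a.e. At most $n(r)$ classes have $\max d_i\ge r$. So \eqref{grad} improves to
\[
|D(V_*-V_0)|\le4A\big(2RCr^{1/3}+2K\rho\,n(r)\big).
\]
This is less than $\eps$ if we choose first $r$ and then $\rho$ small enough.
\end{proof}

\section{Proof of Theorem~\ref{B} and of the Corollary}

Take $V_*$, $\delta$ and $\Gamma_1,\dots,\Gamma_m$ from Proposition~\ref{finite}, and let
\[
\cW=\{V\in C(M):V_*-\delta<V<V_*\}.
\]

\subsection*{Step 1: the candidates}
The \emph{type} of $v\in\cS^\circ(V_*)$ is the set of indices $i$ such that $v$ is above $\Gamma_i$. It is a locally constant function of $v$. Let $\cI$ be the finite set of types that occur; it contains $\emptyset$.

For $V\in\cW$ we have $\cS(V)\subset\cS^\circ(V_*)$. Let $\cS_I(V)$ be the set of elements of $\cS(V)$ of type $I$. After decreasing $\delta$, we have $\cS_I(V)\ne\emptyset$ for all $I\in\cI$ and $V\in\cW$. Lemma~\ref{perron} provides stationary solutions and forward solutions
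\[
w_I(V)=\max\cS_I(V)\quad(I\in\cI),\qquad b_I(V)=\min\cS_I(V)\quad(I\in\cI,\ I\ne\emptyset).
\]
All of them are $K$-Lipschitz and bounded by $K$. Put $b_\emptyset=-\infty$.

The function $w_I(V)$ is nondecreasing in $V$, and $b_I(V)$ is nonincreasing. If $V<V'$, translation by small constants shows that $w_I(V)<w_I(V')$ and, for $I\ne\emptyset$, that $b_I(V)>b_I(V')$. Moreover, for $I\ne\emptyset$,
\begin{equation}\label{right}
b_I(V+c)\uparrow b_I(V)\quad\text{as }c\downarrow0,
\end{equation}
because the limit lies in $\cS_I(V)$ and is at most $b_I(V)$.

\subsection*{Step 2: exponential stability}
Define
\[
\Psi(V)=\sum_{I\in\cI}\big(K+w_I(V)\big)+\sum_{I\in\cI,\ I\ne\emptyset}\big(K-b_I(V)\big).
\]
This function is nondecreasing in $V$, takes values in $[0,4K|\cI|]$, and is $2K|\cI|$-Lipschitz on $M$. For small $\alpha>0$ put
\[
W_0=V_*-\delta/2,\qquad W_{k+1}=W_0+\alpha(1-2^{-k-1})+\alpha\Psi(W_k).
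\]
This sequence stays in $\cW$, is strictly increasing, and converges to some $W_*\in\cW$. The monotone sequences $w_I(W_k)$ and $b_I(W_k)$ converge to functions $w_I^*$ and $b_I^*$. By construction,
\[
W_*-W_k>\alpha\big(w_I^*-w_I(W_k)\big),\qquad W_*-W_k>\alpha\big(b_I(W_k)-b_I^*\big).
\]
Here and in the rest of this step, statements about $b_I$ concern $I\ne\emptyset$.

Put $\kappa=\alpha/2$ and choose $s_0>0$ with $\Omega(2s)<\kappa s/2$ for $0<s\le s_0$. Fix $k$ such that all the differences $w_I^*-w_I(W_k)$ and $b_I(W_k)-b_I^*$ are at most $s_0$. Consider the nonempty open set
\[
\cW'=\{V\in C(M):(W_k+W_*)/2<V<W_*\}.
\]

Let $V\in\cW'$. Then $V\le W_j$ for some $j$, so $w_I(V)\le w_I^*$ and $b_I(V)\ge b_I^*$. Therefore each of the functions
\[
\phi=w_I(V)-w_I(W_k),\qquad\phi=b_I(W_k)-b_I(V)
\]
satisfies $0<\phi\le s_0$ and $W_k<V-\kappa\phi$. By Lemma~\ref{sink}, each $w_I(V)$ is a sink. By \eqref{ac}, for $0<\theta\le1$ and the corresponding $\phi$, the functions $w_I(V)-\theta\phi$ and $b_I(V)+\theta\phi$ are strict subsolutions. Each lies between two functions of type $I$, and so has type $I$. Thus
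\begin{equation}\label{approx}
w_I(V)\text{ and }b_I(V)\text{ are limits of elements of $\cS^\circ(V)$ of type }I.
\end{equation}

\subsection*{Step 3: the basins}
Fix $V\in\cW'$, and write $w_I=w_I(V)$ and $b_I=b_I(V)$. We first show that
\begin{equation}\label{lower}
\varphi>b_I\quad\Longrightarrow\quad\uT^V\varphi\ge w_I .
\end{equation}
By \eqref{approx} there is $v\in\cS^\circ(V)$ of type $I$ with $v\le\varphi$. For $I=\emptyset$, take a very negative constant. The functions $T_tv$ are nondecreasing in $t$, hence are subsolutions, and they lie between $v$ and $w_I$. They are therefore equi-Lipschitz, and converge to a stationary solution $w$ with $v\le w\le w_I$.

Suppose $w\ne w_I$. By \eqref{approx}, some $v'\in\cS^\circ(V)$ of type $I$ exceeds $w$ somewhere. Lemma~\ref{curves}(i) gives a point $(x,w(x))\in\cR(V)$ with $v(x)<w(x)<v'(x)$. By Proposition~\ref{finite}(ii), the class of this point contains some $\Gamma_i$. Then $v$ is below $\Gamma_i$ and $v'$ is above it, although they have the same type. This contradiction shows that $w=w_I$, and proves \eqref{lower}.

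Now let $\varphi$ be arbitrary, and let $J$ be the type of the subsolution $\oT^V\varphi$. Then $\oT^V\varphi\le w_J$. We claim that $\varphi\ge b_J$, and may assume $J\ne\emptyset$. For small $c>0$, Lemma~\ref{gap} gives
\[
\uT^{V+c}\varphi\ge\oT^V\varphi\ge b_J>b_J(V+c).
\]
By compactness of $M$, we have $T_t^{V+c}\varphi>b_J(V+c)$ for large $t$. Lemma~\ref{curves}(ii) gives $\varphi>b_J(V+c)$, and \eqref{right} proves the claim.

Together with \eqref{lower}, this proves \eqref{bounds}, after numbering the types with $\emptyset$ first. If $\min(\varphi-b_J)\ne0$, then $\varphi>b_J$, so $\uT^V\varphi=\oT^V\varphi=w_J$. By \eqref{lower}, $w_J=\max\{w_I:b_I<\varphi\}$. The convergence is exponential because $w_J$ is a sink.

\subsection*{Step 4: density}
Let $\mathcal G$ be the union of all the open sets $\cW'$ obtained in this way. Each $\cW'$ lies within distance $\eps$ of the potential $V_0$ from which it was built. Since $V_0$ and $\eps$ are arbitrary, $\mathcal G$ is dense.

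Suppose that $H$ is Tonelli and $V_0$ is smooth. For small $c>0$ we have $W_*-c\in\cW'$. The function $W_*-c-V_0$ has norm at most $\eps$ and Lipschitz constant at most $\eps+2\alpha K|\cI|$, where $\alpha$ can be chosen arbitrarily small. Since $\cW'$ is open in $C(M)$, smoothing this function gives smooth elements of $\mathcal G$ arbitrarily $C^1$-close to $V_0$. This completes the proof of Theorem~\ref{B}.\qed

\begin{proof}[Proof of the Corollary]
The Hamiltonians $H_n$ in \eqref{trunc} satisfy (H1), (H2) and (D), and they are Tonelli if $H$ is. Take $V$ in the intersection of their sets $\mathcal G$, which is residual in the stated spaces. The sinks of norm less than $n$ are the same for $H$ and $H_n$, so there are finitely many of them.

Each bounded orbit of $H$ is an orbit of $H_n$ for all large $n$. By Theorem~\ref{B} and Lemma~\ref{curves}(iii), all but countably many data on each line $\varphi+\R$ have one of the three stated behaviors. So these data are dense.

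Basins of sinks are open. If $T_t\varphi\to+\infty$, the same is true on the open set $\{\psi>\varphi\}$, whose closure contains $\varphi$. The case of $-\infty$ is symmetric. Hence the set of data with one of the three behaviors has dense interior.
\end{proof}

\section{Proof of Theorem~\ref{C}}

Write $H=\frac12|p|^2+Y(x)\cdot p-a(x)u$, where
\[
Y=(\sin x_1,\,-\cos x_1\sin x_2,\,1),\qquad a=-4\cos x_1\cos x_2 .
\]
The field $Y$ has arbitrarily long orbit segments along which $u$ is first damped and then amplified by exactly the same factor. We show that solutions therefore keep their dependence on the phase $x_3-t$.

Put $m=\sin^4x_2$ and $g=4+(2-\cos x_2)\cos x_1\ge1$. Then $Y\cdot Dm=am$, and
\[
Y\cdot Dg=-(2-\cos x_2)\sin^2x_1-\cos^2x_1\sin^2x_2\le-\sin^2x_2 .
\]
Let $\chi=1-\cos(x_3-t)$ and $z=\eps\,m\,g\,\chi\ge0$. We have $|Dm|^2\le16\sin^6x_2$ and $\chi^2+|D\chi|^2=2\chi$. Hence
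\[
\partial_tz+H(x,z,Dz)=\eps\,m\chi\,Y\cdot Dg+\tfrac12|Dz|^2\le(-\eps+C\eps^2)\,\chi\sin^6x_2 .
\]
Fix $\eps>0$ so small that $z$ is a subsolution. Let $\varphi$ belong to the nonempty open set
\[
\{\varphi\in C(M):z(\cdot,0)<\varphi<z(\cdot,0)+\eps\},
\]
and let $u$ be the corresponding solution. By comparison, $u\ge z\ge0$.

The Lagrangian is $L=\frac12|\xi-Y|^2+au$. Along an orbit $\gamma$ of $Y$, inequality \eqref{dom} therefore gives
\begin{equation}\label{transport}
u(\gamma(t),t)\le\varphi(\gamma(0))\exp\int_0^ta(\gamma(s))\,ds .
\end{equation}
On the orbit $(0,0,t)$ we have $a=-4$, so $u$ does not tend uniformly to $+\infty$. By Lemma~\ref{curves}(iii), $u$ is bounded.

For $T>0$, the formulas
\[
\cos x_1(s)=-\tanh(s-T/2),\qquad\tan\frac{x_2(s)}2=\frac{\cosh(s-T/2)}{\cosh(T/2)},\qquad x_3(s)=s,
\]
with $x_1,x_2\in(0,\pi)$, define an orbit $\gamma:[0,T]\to M$ of $Y$. At both ends $x_2=\pi/2$, so
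\[
\int_0^Ta(\gamma(s))\,ds=\log m(\gamma(T))-\log m(\gamma(0))=0 .
\]
Also $z(\gamma(0),0)=0$, so $\varphi(\gamma(0))<\eps$.

Let $y_T=\big(\arccos(-\tanh(T/2)),\,\pi/2,\,0\big)$. If $T$ is an even multiple of $\pi$, then $\gamma(T)=y_T$, and \eqref{transport} gives $u(y_T,T)<\eps$. If $T$ is an odd multiple of $\pi$, then $u(y_T,T)\ge z(y_T,T)\ge2\eps$. Since $y_T\to(\pi,\pi/2,0)$ as $T\to\infty$, the orbit does not converge in $C(M)$.\qed

\end{document}
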